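\documentclass{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theoremIntro}{Theorem}
\newtheorem{corollaryIntro}[theoremIntro]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}

\title{Pluriharmonic functions and actions of level subgroups of mapping class groups on the line and the circle}
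\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Farb has asked whether the mapping class group of a closed surface of genus $g$ has a finite-index subgroup acting faithfully by homeomorphisms on the line or on the circle. We give a negative answer for the subgroups that contain the Torelli group, in particular for all level subgroups. Their orientation-preserving actions on the line are trivial if $g\ge6$, and those on the circle have finite image if $g\ge8$. The proof takes place on the moduli space of curves. From an action on the line, a construction of Patterson--Sullivan type produces a family of pluriharmonic functions, and then a non-zero cohomology class which vanishes on suitable curves whose monodromy has a fixed point.
\end{abstract}

This article is concerned with the actions on one-dimensional manifolds of the finite-index subgroups of $\Mod_g$, the mapping class group of a closed oriented surface $\Sigma$ of genus $g$. Throughout, an \textit{action} is an action by orientation-preserving homeomorphisms, and a \textit{fixed point} of a group is a point fixed by all its elements. A countable group acts faithfully on $\R$ exactly when it is left-orderable.

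The mapping class group of a hyperbolic surface with one marked point acts faithfully on the circle, by a construction of Nielsen, and that of a surface with non-empty boundary is left-orderable, see \cite{RW}. The group $\Mod_g$ has no such actions because of its finite subgroups, but this obstruction disappears in finite index. Farb has therefore raised the following question.

\begin{question*}[{\cite[\S6]{Farb}}]
Does $\Mod_g$ have a finite-index subgroup which acts faithfully on the circle? Does it have one which acts faithfully on the line?
\end{question*}

The standard torsion-free subgroups of finite index are the \textit{level subgroups}
\[
\Mod_g[\ell]:=\ker\big(\Mod_g\to\Sp_{2g}(\Z/\ell)\big),\qquad \ell\ge3.
\]
They contain the Torelli group $\I_g:=\ker(\Mod_g\to\Sp_{2g}(\Z))$. Our first result answers the question on the line for all of them.

\begin{theoremIntro}\label{thm-line}
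Let $g\ge6$ and let $\Gamma$ be a finite-index subgroup of $\Mod_g$ containing $\I_g$. Then every action of $\Gamma$ on $\R$ is trivial.
\end{theoremIntro}

\begin{corollaryIntro}
For $g\ge6$, no level subgroup of $\Mod_g$ is left-orderable, and none has a non-trivial left-orderable quotient.
\end{corollaryIntro}

With a slightly larger genus, the same method applies to the circle.

\begin{theoremIntro}\label{thm-circle}
Let $g\ge8$ and let $\Gamma$ be a finite-index subgroup of $\Mod_g$ containing $\I_g$. Then every action of $\Gamma$ on the circle factors through a finite group.
\end{theoremIntro}

These theorems do not answer Farb's question in full: we say nothing about arbitrary finite-index subgroups, nor about smaller genera. Some bound on the genus is needed. Indeed, $\Mod_2[4]$ embeds in the pure mapping class group of the sphere with six punctures, which is an iterated extension of free groups and hence left-orderable.

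Both theorems come from a statement about Kähler manifolds. Let $\Xb$ be a compact connected Kähler manifold of dimension $n\ge2$, let $D\subset\Xb$ be a possibly empty divisor with simple normal crossings, and set $X:=\Xb\setminus D$ and $G:=\pi_1(X)$. A \textit{local group} is the image in $G$ of $\pi_1(U\setminus D)$, where $U$ is a coordinate polydisk in which $D$ is a union of coordinate hyperplanes.

\begin{theoremIntro}\label{thm-kahler}
Assume that $G$ has a non-trivial action on $\R$, and that each local group has a fixed point in every action of $G$ on $\R$. Then there are an action $\rho$ of $G$ on $\R$, a class $\Omega\in H^{1,1}(\Xb,\R)$ and a non-zero continuous semipositive $(1,1)$-form $T_0$ on $X$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every smooth closed real $(n-1,n-1)$-form $R$ on $\Xb$, we have $\Omega\cdot[R]=\int_XT_0\wedge R$.
\item Let $Z\subset\Xb$ be an irreducible compact curve which is either disjoint from $D$, or contained in the smooth locus of $D$ with $D\cdot Z\ne0$. If $Z$ has a connected neighborhood $U$ such that $\rho(\pi_1(U\setminus D))$ has a fixed point, then $\Omega\cdot Z=0$.
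\end{enumerate}
\end{theoremIntro}

To deduce Theorem \ref{thm-line}, we take for $X$ a moduli space of curves with level structure. Among two disjoint subsurfaces of genus 3, one supports a subgroup with a fixed point. Thus $\Omega$ vanishes on certain curves at the boundary of the moduli space. By a theorem of Putman, there are so few classes of degree 2 that this forces $T_0=0$.

The proof of Theorem \ref{thm-kahler} bears some resemblance to Sarem's work on quotients of the ball \cite{Sarem}. He computes the Levi form of a function defined by the mass of the Patterson--Sullivan measures $(\mu_x)$, which had been introduced in \cite{CMW}. This gives an invariant semipositive form, and rigidity follows by testing this form on compact subvarieties. Our measures live on the line on which the group acts, and we consider the masses of half-lines. The Levi form, whose sign in \cite{Sarem} comes from negative curvature, is controlled here by an integration by parts along the line.

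Several ingredients are borrowed. Harmonic measures for foliations are due to Garnett \cite{Garnett}, and their use as a coordinate on the fibers of a flat circle bundle is due to Thurston, see \cite{AMN}. Harmonic coordinates for symmetric random walks on the line were constructed in \cite{DKNP}, and Proposition \ref{prop-harmonic} is a continuous analogue of this construction. Lemma \ref{lem-dense} is in the spirit of Deroin's almost periodic actions \cite{Deroin}. The passage from harmonic to pluriharmonic functions follows the pattern of Siu and Sampson \cite{Siu,Sampson}, and of \cite{JZ} in the non-compact case. Semipositive forms that detect subvarieties with bounded monodromy are familiar for linear representations, see \cite{Eys}.

Let us also recall what was known about Farb's question. Finite-index subgroups of $\Mod_g$, $g\ge2$, have no faithful action of class $\mathcal C^2$ on the circle \cite{BKK}. The $\mathcal C^1$ actions of the full group are studied in \cite{Parwani}, and the continuous actions of the full group of a surface with one marked point are classified in \cite{MW}, with the help of torsion elements. For actions that factor through a finite-index subgroup of $\Sp_{2g}(\Z)$, Theorems \ref{thm-line} and \ref{thm-circle} are due to Witte \cite{Witte}, and general lattices of higher rank are treated in \cite{DH}. To our knowledge, the left-orderability of $\Mod_g[\ell]$ had not been decided for any $g\ge3$ and $\ell\ge3$.

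Section \ref{sec-prelim} collects preliminaries on actions on the line and on Poincaré metrics. In Section \ref{sec-harmonic} we construct an invariant family of harmonic functions. Its Levi form is studied in Section \ref{sec-levi}, where Theorem \ref{thm-kahler} is proved. Section \ref{sec-mod} uses only the statements of Theorem \ref{thm-kahler} and Lemma \ref{lem-commuting}, and contains the proofs of Theorems \ref{thm-line} and \ref{thm-circle}.

\tableofcontents

\section{Actions on the line and complements of divisors}\label{sec-prelim}

We first prove two lemmas on one-dimensional dynamics. We then equip $X$ with a complete metric, and build from an action of $G$ a height function with bounded derivatives.

\subsection{Generalities on actions on the line}

We use the following classical facts, see \cite{Ghys,DNR}. A finitely generated group acting on $\R$ without fixed point either has a closed discrete orbit, or has a unique non-empty minimal closed invariant set. In the second case, collapsing the closures of the complementary intervals gives a minimal action on $\R$. The same alternative holds on the circle, with finite orbits in place of discrete ones. By Hölder's theorem, a group acting freely on the line embeds in $\R$, and a group acting freely on the circle is Abelian. Finally, the Euler class of an action on the circle is unchanged by such a collapse, and its image in real cohomology vanishes if there is an invariant probability measure.

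\begin{lemma}\label{lem-commuting}
Let $H_1$ and $H_2$ be finitely generated groups.
\begin{enumerate}[label=(\alph*)]
\item If $H_1\times H_2$ acts on $\R$, then for some $i$ there is a morphism $h:H_i\to\R$ whose kernel has a fixed point, and which vanishes on every element having a fixed point.
\item If $H_1\times H_2$ acts on the circle, then the real Euler class vanishes on $H_1$ or on $H_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $H_1$ has a fixed point, take $i=1$ and $h=0$. If it has an infinite closed discrete orbit, take for $h$ its action by translations on this copy of $\Z$. Otherwise $H_2$ preserves the minimal set of $H_1$, so it acts on the collapsed line. There, the fixed set of an element of $H_2$ is closed and $H_1$-invariant, so it is empty or everything. By Hölder's theorem, the kernel of the collapsed action of $H_2$ is the kernel of a morphism $h:H_2\to\R$. This kernel contains the elements having a fixed point, and it fixes the endpoints of each fiber of the collapsing map.

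(b) Either $H_1$ has a finite orbit, or the same argument shows that $H_2$ acts on the collapsed circle through an Abelian group, which preserves a probability measure.
\end{proof}

Let $G$ be a group with a finite symmetric generating set $S$, acting on $\R$ without fixed point. The homeomorphism $\theta\mapsto\max_{\sigma\in S}\sigma\theta$ moves every point to the right, and its inverse is $\theta\mapsto\min_{\sigma\in S}\sigma\theta$. After a conjugation, we therefore have
\begin{equation}\label{eq-normalized}
\max_{\sigma\in S}\sigma\theta=\theta+1\quad\text{and}\quad\min_{\sigma\in S}\sigma\theta=\theta-1\qquad\text{for all }\theta\in\R.
\end{equation}
We call such an action \textit{normalized}. Each $\gamma\in G$ then has bounded displacement $\sup_\theta|\gamma\theta-\theta|$. Moreover each orbit is \textit{coarsely dense}, meaning that the distance to it is a bounded function on $\R$.

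\begin{lemma}\label{lem-dense}
Let $G$ be a finitely generated group with a non-trivial action on $\R$. There is a normalized action of $G$ with the following property: if a subgroup $P<G$ has a fixed point in every action of $G$ on $\R$, then its fixed set for this action is coarsely dense.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the space of left-invariant total preorders on $G$ for which $1\prec\sigma$ for some $\sigma\in S$. It is compact for the product topology, and $G$ acts on it through right multiplication. A point $\theta$ which is not fixed in some action defines an element $\preceq_\theta$ of $\mathcal O$, by comparing the points $\gamma\theta$. Thus $\mathcal O$ is non-empty.

Conversely, every element of $\mathcal O$ is of this form, for an action without fixed point. Indeed, it defines a totally ordered coset space $G/H$ with no largest or smallest element. The lexicographic product $(G/H)\times\Q$ is order-isomorphic to $\Q$, and the action of $G$ on it extends to $\R$.

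Let $\mathcal O_0\subset\mathcal O$ be a minimal non-empty closed invariant set, and choose a normalized action with a point $\theta_0$ such that $\preceq_{\theta_0}$ lies in $\mathcal O_0$. Let $P$ be as in the statement. For $\gamma\in G$, consider the closed set $\mathcal O_\gamma$ of preorders for which $\gamma$ is an upper bound or a lower bound of $P$. By the previous paragraph and the assumption on $P$, these sets cover $\mathcal O$. By Baire's theorem, one of them, say $\mathcal O_\gamma$, contains a non-empty open subset of $\mathcal O_0$.

By minimality and compactness, there is then a finite set $E\subset G$ such that for every $\theta\in G\theta_0$, the preorder $\preceq_{e\theta}$ lies in $\mathcal O_\gamma$ for some $e\in E$. The supremum or the infimum of $Pe\theta$ is a fixed point of $P$ lying between $e\theta$ and $\gamma e\theta$, hence at bounded distance from $\theta$. Since $G\theta_0$ is coarsely dense, the lemma follows.
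\end{proof}

\subsection{Poincaré metrics}

Until the end of Section \ref{sec-levi}, $\Xb,D,X$ and $G$ are as in Theorem \ref{thm-kahler}, and $\Xt$ is the universal cover of $X$. We write $d^c=i(\overline\partial-\partial)$ and $\Delta=\operatorname{div}\nabla$.

Let $\omega_0$ be a Kähler form on $\Xb$. For each component of $D$, choose a defining section $s_j$ and a Hermitian metric such that $L_j:=-\log|s_j|^2\ge1$. Set $v:=\sum_j\log L_j$. For $A$ large enough,
\[
\omega:=A\omega_0-dd^cv
\]
is a complete Kähler metric on $X$, of finite volume and bounded curvature. Near a point of $D$ it is equivalent to a product of hyperbolic cusps and Euclidean disks, see \cite{CG,Kob}. All norms refer to this metric. Smooth forms on $\Xb$ are bounded.

By completeness, there are compactly supported functions $0\le\zeta\le1$ tending to 1 with $\sup|d\zeta|\to0$. They give Gaffney's form of Stokes' formula: if a $(2n-1)$-form $\eta$ and its distributional derivative $d\eta$ are integrable, then $\int_Xd\eta=0$.

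We denote by $\overline f$ the mean value of a function $f$ on $X$.

\begin{lemma}\label{lem-L4}
If $A$ is large enough, there is a constant $C$ such that every bounded smooth function $f$ on $X$ with bounded Laplacian satisfies
\[
\lVert f-\overline f\rVert_{L^4}+\lVert df\rVert_{L^4}\le C\lVert\Delta f\rVert_{L^4}.
\]
\end{lemma}

\begin{proof}
The forms $dd^cL_j$ extend smoothly to $\Xb$, so that
\[
\omega\ge(A-A_0)\omega_0+\sum_jd\log L_j\wedge d^c\log L_j
\]
with $A_0$ independent of $A$. Hence $|dv|$ is bounded. The eigenvalues of $A\omega_0$ with respect to $\omega$ are at most $A/(A-A_0)$, and the smallest one tends to 0 at $D$. As $dd^cv=A\omega_0-\omega$, we get $\Delta v\le-c<0$ outside a compact set. For $f$ compactly supported outside this set,
\[
c\int f^2\le-\int f^2\Delta v\le C\lVert f\rVert_{L^2}\lVert df\rVert_{L^2}.
\]
So 0 is not in the essential spectrum of $\Delta$. The heat semigroup $P_\tau$ therefore decays exponentially on the functions of mean zero in $L^2$, and by interpolation in $L^4$.

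Since the Ricci curvature is bounded below, we have $|dP_\tau h|^2\le C\tau^{-1}P_\tau(h^2)$ for $0<\tau\le1$, see \cite[\S4.7]{BGL}. Consequently, for $h$ of mean zero,
\[
\lVert dP_\tau h\rVert_{L^4}\le C\tau^{-1/2}e^{-c'\tau}\lVert h\rVert_{L^4}
\]
for some $c'>0$ and all $\tau>0$. It remains to write $f-\overline f=-\int_0^\infty P_\tau\Delta f\,d\tau$.
\end{proof}

\subsection{A height function}

We fix a normalized action of $G$ given by Lemma \ref{lem-dense}. By the assumption of Theorem \ref{thm-kahler}, each local group has a coarsely dense fixed set.

\begin{lemma}\label{lem-height}
There is a $G$-invariant function $\phi:\Xt\times\R\to\R$, smooth in $x\in\Xt$ and non-decreasing in $\theta\in\R$, such that $|d_x\phi|+|\Delta_x\phi|$ is bounded, and $|\phi(x,\theta)-\theta|$ is bounded on $K\times\R$ for every compact set $K\subset\Xt$.
\end{lemma}

\begin{proof}
Cover $\Xb$ by finitely many polydisks $U_a$ as in the definition of local groups, and let $(\chi_a)$ be a subordinate smooth partition of unity. Choose a component $\widetilde U_a$ of the preimage of $U_a\setminus D$ in $\Xt$. Its stabilizer $P_a$ is a local group. Let $r_a(\theta)$ be the largest fixed point of $P_a$ which is at most $\theta$. The function $r_a$ is non-decreasing, $P_a$-invariant and at bounded distance from the identity. The formula
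\[
\phi_a(\gamma x,\gamma\theta):=r_a(\theta),\qquad x\in\widetilde U_a,\ \gamma\in G,
\]
defines an invariant function above $U_a\setminus D$, which is locally constant in $x$.

If $V\subset U_a\cap U_b$ is a connected open set, then $\phi_a-\phi_b$ is bounded above $V\setminus D$. Indeed, by invariance it suffices to check this on one component of the preimage. There $\phi_a-\phi_b=r_a(\gamma\theta)-r_b(\gamma'\theta)$ for two fixed elements $\gamma,\gamma'$, which have bounded displacement. By compactness, $\phi_a-\phi_b$ is bounded above the intersection of the supports of $\chi_a$ and $\chi_b$.

Set $\phi:=\sum_a\chi_a\phi_a$. Above the support of $\chi_b$ we have $d_x\phi=\sum_a(\phi_a-\phi_b)d\chi_a$, and similarly for $dd^c\phi$, so these forms are bounded. The last property follows again from bounded displacement.
\end{proof}

\section{An invariant foliation by harmonic graphs}\label{sec-harmonic}

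In this section we imitate Patterson's construction, placing the atoms on an orbit in the line and weighting them by a resolvent of the Laplacian. We estimate the masses of half-lines, and then let the spectral parameter tend to 0.

\begin{definition}
A \textit{foliation by graphs} is a $G$-invariant set $\F$ of smooth functions on $\Xt$, called \textit{leaves}, whose graphs partition $\Xt\times\R$, and such that for some constant $C_0$
\begin{equation}\label{eq-harnack}
|d(F_1-F_2)|\le C_0|F_1-F_2|\qquad\text{for all }F_1,F_2\in\F.
\end{equation}
Its \textit{slope} is the family of 1-forms $\alpha_t(x):=dF(x)$, where $F$ is the leaf with $F(x)=t$.
\end{definition}

The forms $\alpha_t$ descend to $X$ and satisfy $|\alpha_t-\alpha_{t'}|\le C_0|t-t'|$. Fix $o\in\Xt$ and let $F_s$ be the leaf with $F_s(o)=s$. By \eqref{eq-harnack},
\begin{equation}\label{eq-bilip}
e^{-C_0d(o,x)}\le\frac{F_s(x)-F_{s'}(x)}{s-s'}\le e^{C_0d(o,x)}.
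\end{equation}
In particular $G$ acts on the space of leaves $\F\simeq\R$ by increasing homeomorphisms.

\begin{proposition}\label{prop-harmonic}
There is a foliation by graphs whose leaves are harmonic and not all constant, and whose slope satisfies $\sup_t\lVert\alpha_t\rVert_{L^4(X)}<\infty$.
\end{proposition}

\subsection{Atomic measures on the line}

Let $K_0$ be a small closed ball centered at $o$ which embeds in $X$, and let $b\ge0$ be a non-zero smooth function supported in $K_0$. For $0<\varepsilon\le1$, set
\[
u:=(\varepsilon-\Delta)^{-1}b>0
\]
on $\Xt$. In this section, constants are independent of $\varepsilon$.

We have $|du|\le C_0u$. At distance at least 1 from $K_0$, this is the gradient estimate of Cheng and Yau \cite{CY} for positive solutions of $\Delta u=\varepsilon u$. On a compact neighborhood of the remaining set, $u\ge(1-\Delta)^{-1}b$ is bounded below. So $\Delta u/u$ is bounded there, and the claim follows from Harnack's inequality and interior estimates.

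For $\gamma\in G$, write $u_\gamma(x):=u(\gamma^{-1}x)$ and $\theta_\gamma:=\gamma\cdot0\in\R$. Consider the equivariant family of measures on $\R$ and its total mass
\[
\nu_x:=\sum_{\gamma\in G}u_\gamma(x)\,\delta_{\theta_\gamma},\qquad m(x):=\sum_{\gamma\in G}u_\gamma(x).
\]
Viewing $b$ as a function on $X$, we have $m=(\varepsilon-\Delta)^{-1}b$ on $X$. Hence
\begin{equation}\label{eq-mass}
\varepsilon m\le\sup b,\qquad\overline m=\overline b/\varepsilon,\qquad\sum_\gamma|\Delta u_\gamma|\le2\sup b.
\end{equation}
By elliptic regularity, the series defining $m$ converges absolutely and locally uniformly with all its derivatives.

Let $\F_\varepsilon$ consist of the functions
\[
x\longmapsto\nu_x\big((-\infty,\theta)\big)+c\,\nu_x(\{\theta\}),\qquad\theta\in\R,\ c\in[0,1],
\]
together with the constants $t\le0$ and the functions $m+t$ with $t\ge0$. This set is $G$-invariant, and its elements take all real values at each point. The difference of two of them is, up to sign, a non-negative combination of the $u_\gamma$ and of the constant 1. So $\F_\varepsilon$ is a foliation by graphs with constant $C_0$. By \eqref{eq-mass}, its leaves satisfy $|\Delta F|\le C$. We denote its slope by $\alpha^\varepsilon$, and we will normalize it by
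\[
M:=\sup_{y\in\R}\nu_o\big([y,y+1)\big).
\]
Note that $M\ge u(o)$ is bounded below.

\begin{lemma}\label{lem-upper}
We have $\lVert\alpha^\varepsilon_t\rVert_{L^4}\le CM$ for all $t$. Moreover, for every $y\in\R$ and every compact set $K\subset\Xt$, the leaf $F(x)=\nu_x((-\infty,y))$ satisfies $|F-F(o)|\le C_KM$ on $K$, with $C_K$ independent of $y$.
\end{lemma}

\begin{proof}
Let $p(r):=(1+e^r)^{-1}$ and $q:=-p'=p(1-p)$. Then $|q'|\le q$, $|q''|\le q$ and $\min(p,1-p)\le2q$. Set $\phi_\gamma(x):=\phi(x,\theta_\gamma)$. For $y\in\R$ and a small constant $\kappa\in(0,1)$, define two bounded smooth functions on $X$ by
\[
f_y:=\sum_\gamma p\big(\kappa(\phi_\gamma-y)\big)u_\gamma,\qquad w_y:=\sum_\gamma q\big(\kappa(\phi_\gamma-y)\big)u_\gamma.
\]

\underline{Step 1.} We estimate $f_y$ and $w_y$.

Lemma \ref{lem-height}, the bound $|du_\gamma|\le C_0u_\gamma$ and \eqref{eq-mass} give
\[
|\Delta f_y|+|\Delta w_y|\le C\kappa w_y+C,
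\]
with $C$ independent of $\kappa$ and $y$. By Lemma \ref{lem-L4},
\[
\lVert w_y\rVert_{L^4}\le C\lVert w_y-\overline{w_y}\rVert_{L^4}+C\sup_{K_0}w_y\le C\kappa\lVert w_y\rVert_{L^4}+C+C\sup_{K_0}w_y.
\]
We fix $\kappa$ so that the first term on the right can be absorbed. On $K_0$ we have
\[
w_y\le C\sum_\gamma e^{-\kappa|\theta_\gamma-y|}u_\gamma(o)\le CM.
\]
Applying Lemma \ref{lem-L4} once more, we obtain
\begin{equation}\label{eq-fw}
\lVert w_y\rVert_{L^4}+\lVert f_y-\overline{f_y}\rVert_{L^4}+\lVert df_y\rVert_{L^4}\le CM.
\end{equation}

\underline{Step 2.} We compare $f_y$ with the leaves.

Fix $x\in\Xt$, and let $F$ be the sum of the $u_\gamma$ over those $\gamma$ with $\phi_\gamma(x)<y$. It is a leaf, because $\phi(x,\cdot)$ is non-decreasing. At the point $x$ we have $|F-f_y|+|dF-df_y|\le Cw_y$. Since $\alpha^\varepsilon$ is Lipschitz in $t$, it follows that
\[
|\alpha^\varepsilon_t|\le|df_y|+Cw_y+C_0|f_y-\overline{f_y}|\qquad\text{for }t=\overline{f_y}.
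\]
As $y$ varies, $\overline{f_y}$ takes all values in $(0,\overline m)$, and \eqref{eq-fw} gives the first claim for these values of $t$. For $t\le0$ we have $\alpha^\varepsilon_t=0$. For $t\ge\overline m$ we have $|\alpha^\varepsilon_t|\le|dm|+C_0|m-\overline m|$, which is bounded in $L^4$ by Lemma \ref{lem-L4}.

Finally, let $F(x)=\nu_x((-\infty,y))$. On a compact set $K$,
\[
|F-f_y|\le C_K\sum_\gamma e^{-\kappa|\theta_\gamma-y|}u_\gamma(o)\le C_KM.
\]
So $(F-\overline{f_y})/M$ is bounded in $L^4_{\mathrm{loc}}$. Its Laplacian is bounded, hence it is locally bounded. This is the second claim.
\end{proof}

\begin{lemma}\label{lem-lower}
The number $M$ tends to infinity as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
For fixed $\varepsilon$, the slope $\alpha=\alpha^\varepsilon$ is bounded and locally Lipschitz in $(x,t)$. We differentiate the relation $dF(x)=\alpha_{F(x)}(x)$. For almost every $(x,t)$, the leaf $F$ through this point satisfies
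\[
\Delta F(x)=\operatorname{div}\alpha_t+\tfrac12\partial_t|\alpha_t|^2.
\]
Let $t_0:=\min_{x\in K_0}\nu_x((-\infty,0))$ and let $0<t<t_0$. If $x\notin GK_0$, then $\Delta F(x)\ge0$. If $x\in K_0$, the leaf through $(x,t)$ does not involve the atom at 0, so $\Delta F(x)=\varepsilon t$. Integrating over $X\times[0,t_0]$ and using $\alpha_0=0$, we get
\[
\lVert\alpha_{t_0}\rVert_{L^2}^2\ge\varepsilon\operatorname{vol}(K_0)\,t_0^2.
\]
By Lemma \ref{lem-upper} and \eqref{eq-harnack}, we conclude that $\nu_o((-\infty,0))\le CM\varepsilon^{-1/2}$.

The same argument applies to the action conjugated by $\theta\mapsto-\theta$, which changes $M$ by a factor at most 2. It bounds $\nu_o((0,\infty))$ in the same way. Since $\nu_o(\{0\})\le M$, we obtain $m(o)\le CM\varepsilon^{-1/2}$.

On the other hand $\lVert m-\overline m\rVert_{L^4}\le C$, and $m\le Cm(o)$ on $K_0$. Therefore $\overline b/\varepsilon=\overline m\le Cm(o)+C$. Hence $M\ge c\,\varepsilon^{-1/2}$ for some $c>0$.
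\end{proof}

\subsection{Proof of Proposition \ref{prop-harmonic}}

\begin{proof}[Proof of Proposition \ref{prop-harmonic}]
For each $\varepsilon$, choose $y$ with $\nu_o([y,y+1))\ge M/2$, and let $F^*(x):=\nu_x((-\infty,y))$. By \eqref{eq-normalized}, there is $\sigma\in S$ with $\sigma y=y+1$, and then
\begin{equation}\label{eq-nonconstant}
F^*(\sigma^{-1}o)-F^*(o)=\nu_o\big([y,y+1)\big)\ge M/2.
\end{equation}
The functions $(F-F^*(o))/M$, for $F\in\F_\varepsilon$, form a foliation by graphs with constant $C_0$. Denote its leaves by $F^\varepsilon_s$, where $F^\varepsilon_s(o)=s$.

By Lemma \ref{lem-upper} and \eqref{eq-bilip}, the functions $(x,s)\mapsto F_s^\varepsilon(x)$ are locally bounded and locally Lipschitz in $s$, uniformly in $\varepsilon$. By Lemma \ref{lem-lower}, their Laplacians in $x$ tend uniformly to 0. Along a sequence $\varepsilon\to0$, they thus converge locally uniformly, together with their first derivatives in $x$, to a family $(F_s)$ of harmonic functions.

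The inequalities \eqref{eq-harnack} and \eqref{eq-bilip} and the $G$-invariance pass to the limit, so $(F_s)$ is a foliation by graphs. The slopes converge locally uniformly, and the $L^4$ bound follows from Lemma \ref{lem-upper} and Fatou's lemma. Since $S$ is finite, \eqref{eq-nonconstant} shows that $F_0$ is not constant.
\end{proof}

\section{The Levi form of the leaves}\label{sec-levi}

Let $\F=(F_s)$ be given by Proposition \ref{prop-harmonic}. We show that its leaves are pluriharmonic, and we deduce Theorem \ref{thm-kahler}.

\subsection{Pluriharmonicity}

Define forms on $X$ depending on $t\in\R$ by evaluating
\[
\alpha=dF,\qquad\beta=d^cF,\qquad B=dd^cF,\qquad T=\alpha\wedge\beta
\]
at $x$, where $F$ is the leaf through $(x,t)$. The forms $B$ and $T$ are real of type $(1,1)$, and $T$ is semipositive. We denote by a prime the derivative in $t$, and by $d$ the exterior derivative on $X$ at fixed $t$.

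The quotients in \eqref{eq-bilip} are locally bounded harmonic functions. So all the $x$-derivatives of $F_s$ are locally Lipschitz in $s$, and the four forms above are locally Lipschitz in $(x,t)$. For almost every $s$, these quotients converge as $s'\to s$ on a countable dense subset of $\Xt$. They then converge smoothly on compact sets to a positive function $k_s=\partial_sF_s$. Along almost every leaf, we have
\[
\alpha'=dk/k,\qquad\beta'=d^ck/k,\qquad B'=dd^ck/k.
\]
Recall that $|\alpha'|=|\beta'|\le C_0$. Moreover,
\begin{equation}\label{eq-type}
(\alpha'\wedge\beta)^{1,1}=(\alpha\wedge\beta')^{1,1}=\tfrac12T'.
\end{equation}

\begin{lemma}
The following identities hold in the sense of distributions on $X\times\R$:
\begin{align}
d\beta+T'&=B+\alpha'\wedge\beta,\label{eq-1}\\
dT&=\alpha'\wedge T-\alpha\wedge B,\label{eq-2}\\
d(\beta\wedge B)+(T\wedge B)'&=B\wedge B+\alpha'\wedge\beta\wedge B,\label{eq-3}\\
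d(T\wedge\beta')&=T\wedge B'-\alpha\wedge\beta'\wedge B.\label{eq-4}
\end{align}
\end{lemma}

\begin{proof}
Let $\eta$ be one of the forms $\beta$, $T$, $\beta\wedge B$, $T\wedge\beta'$. For almost every $s$, the form $\eta^s(x):=\eta(x,F_s(x))$ is smooth. Let $\widehat\eta$ be the form on $X\times\R$ whose value along this leaf is $k_s^{-1}d(k_s\eta^s)$. The four right-hand sides are the four forms $\widehat\eta$.

Work in a chart of $X$. Let $f(x,t)$ be a test function and $\xi$ a form with constant coefficients of the appropriate degree. Stokes' formula on each leaf and the change of variables $t=F_s(x)$, $dt=k_s\,ds$ give
\[
0=\int ds\int d\big(f(x,F_s)\,k_s\eta^s\big)\wedge\xi=\int dt\int\big((df+f'\alpha)\wedge\eta+f\widehat\eta\big)\wedge\xi.
\]
This means that $d\eta+(\alpha\wedge\eta)'=\widehat\eta$. It remains to note that $\alpha\wedge T=0$.
\end{proof}

\begin{proposition}\label{prop-pluri}
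The leaves of $\F$ are pluriharmonic.
\end{proposition}

\begin{proof}
In this proof, identities between 4-forms are understood after multiplication by $\omega^{n-2}$. Since $B$ has type $(1,1)$, Formula \eqref{eq-type} gives $\alpha'\wedge\beta\wedge B=\alpha\wedge\beta'\wedge B=\frac12T'\wedge B$. So \eqref{eq-3} and \eqref{eq-4} read
\begin{align*}
B\wedge B&=d(\beta\wedge B)+(T\wedge B)'-\tfrac12T'\wedge B,\\
\tfrac32T'\wedge B&=(T\wedge B)'-d(T\wedge\beta').
\end{align*}
Eliminating $T'\wedge B$, we find that $B\wedge B$ is a divergence on $X\times\R$:
\begin{equation}\label{eq-bochner}
3B\wedge B=2(T\wedge B)'+d\big(3\beta\wedge B+T\wedge\beta'\big).
\end{equation}
The leaves are harmonic, so $B$ is primitive and $B\wedge B\wedge\omega^{n-2}=-c_n|B|^2\omega^n$ with $c_n>0$.

Let $\zeta(x)$ and $\chi(t)$ be compactly supported cut-off functions with values in $[0,1]$, such that $|d\zeta|\le\delta\le1$. Testing \eqref{eq-bochner} against $\zeta^2\chi^2$ gives
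\[
\iint\zeta^2\chi^2|B|^2\le C\iint\zeta^2\chi|\chi'||\alpha|^2|B|+C\delta\iint\zeta\chi^2\big(|\alpha||B|+|\alpha|^2\big).
\]
By the Cauchy--Schwarz inequality,
\[
\iint\zeta^2\chi^2|B|^2\le C\int\Big(|\chi'|^2\lVert\alpha_t\rVert_{L^4}^4+\delta\chi^2\lVert\alpha_t\rVert_{L^2}^2\Big)dt\le C\int\big(|\chi'|^2+\delta\chi^2\big)dt.
\]
We first let $\zeta\to1$ with $\delta\to0$, and then $\chi\to1$ with $\int|\chi'|^2\to0$. This shows that $B=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-kahler}}

\begin{proof}[Proof of Theorem \ref{thm-kahler}]
Let $\rho$ be the action of $G$ on $\F\simeq\R$. After adding a constant to all leaves, we can assume that $\alpha_0$ is not identically zero. We take $T_0=\alpha_0\wedge\beta_0$.

\underline{Step 1.} We construct the class $\Omega$.

By Proposition \ref{prop-pluri}, Identity \eqref{eq-2} becomes $dT=\alpha'\wedge T$. Separating types, we get $d^cT=\beta'\wedge T$, and \eqref{eq-4} then says that $dd^cT=0$. For a test function $\chi(t)$, the form $T^\chi:=\int\chi(t)T_t\,dt$ is thus $dd^c$-closed, and $T^\chi$, $dT^\chi$ and $d^cT^\chi$ are integrable.

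Let $\xi$ be a smooth $(n-2,n-2)$-form on $\Xb$. We have
\[
T^\chi\wedge dd^c\xi=d\big(T^\chi\wedge d^c\xi-d^cT^\chi\wedge\xi\big),
\]
so $\int_XT^\chi\wedge dd^c\xi=0$ by Stokes' formula. As $t\mapsto T_t$ is continuous in $L^1$, the same holds for $T_0$. By the $dd^c$-lemma on $\Xb$, the map $R\mapsto\int_XT_0\wedge R$ on closed forms descends to $H^{n-1,n-1}(\Xb,\R)$. Poincaré duality provides the class $\Omega$ of assertion (a).

Now let $Z$ and $U$ be as in (b). Shrinking $U$, we can assume that $D\cap U$ is either empty, or smooth and connected. A leaf fixed by $\pi_1(U\setminus D)$ descends to a pluriharmonic function $\varphi$ on $U\setminus D$, which satisfies $d\varphi(x)=\alpha_{\varphi(x)}(x)$.

\underline{Step 2.} The function $\varphi$ extends smoothly to $U$.

We have $|d\varphi|\le|\alpha_0|+C_0|\varphi|$, so $d(\operatorname{arsinh}\varphi)$ is square integrable. Take a polydisk in which $D=\{z_1=0\}$, and write
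\[
\varphi=a\log|z_1|+\operatorname{Re}\sum_{j\in\Z}h_j(z')z_1^j,
\]
with $a\in\R$ and $h_j$ holomorphic in the other coordinates $z'$. By the local form of $\omega$ and conformal invariance, for almost every $z'$ the function $\operatorname{arsinh}\varphi(\cdot,z')$ has finite Dirichlet integral near $z_1=0$. Hence there are circles $|z_1|=r$, with $r\to0$, on which its oscillation is at most 1.

The mean of $\varphi$ on such a circle is $O(|\log r|)$, so $\varphi=O(|\log r|)$ on the whole circle. Computing Fourier coefficients gives $h_j=0$ for $j<0$. The number $a$ is locally constant along $D\cap U$, hence constant, and $dd^c\varphi=2\pi a[D]$ as currents on $U$. Evaluating the cohomology class of this current on $Z$ gives $a\,D\cdot Z=0$. Thus $a=0$, as required.

\underline{Step 3.} We compute $\Omega\cdot Z$.

The class of $Z$ contains a smooth closed real $(n-1,n-1)$-form $R$ with compact support in $U$. Indeed, Hodge theory gives $[Z]=R_0+dd^c\Psi$, where $R_0$ is harmonic and the current $\Psi$ is smooth outside $Z$. One takes $R=R_0+dd^c((1-\chi)\Psi)$, with $\chi$ compactly supported in $U$ and equal to 1 near $Z$.

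On $U\setminus D$, consider the locally Lipschitz 1-form $\Theta(x):=\int_0^{\varphi(x)}\beta_t(x)\,dt$. By \eqref{eq-type} and \eqref{eq-1}, we have $(d\beta)^{1,1}=-\frac12T'$. Since $T_{\varphi(x)}(x)=d\varphi\wedge d^c\varphi$, we get
\[
(d\Theta)^{1,1}=d\varphi\wedge d^c\varphi-\tfrac12\big(d\varphi\wedge d^c\varphi-T_0\big)=\tfrac12d(\varphi\,d^c\varphi)+\tfrac12T_0.
\]
Therefore
\[
T_0\wedge R=d\big((2\Theta-\varphi\,d^c\varphi)\wedge R\big).
\]
By Step 2, $\varphi$ and $d\varphi$ are bounded on the support of $R$, where $|\Theta|\le C(|\alpha_0|+1)$. Stokes' formula applies and gives $\Omega\cdot Z=\int_XT_0\wedge R=0$.
\end{proof}

\section{Level subgroups of mapping class groups}\label{sec-mod}

We recall the results on mapping class groups and moduli spaces that we need, and check the assumption of Theorem \ref{thm-kahler} on local groups. We then prove Proposition \ref{prop-main}, which implies both Theorem \ref{thm-line} and Theorem \ref{thm-circle}.

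\subsection{Generalities on level subgroups and moduli spaces}\label{ss-moduli}

For a compact surface $\Sigma'$ with boundary, $\Mod(\Sigma')$ denotes its mapping class group relative to the boundary. It is finitely generated, and the boundary twists are central. Its abelianization is finite if the genus is at least 2. It is generated by twists about non-separating curves if the genus is positive and the boundary is connected, see \cite{FM}.

\begin{theorem*}[\cite{Mennicke,Hain,Putman,Johnson79,Johnson85}]
Let $g\ge5$ and let $\Gamma$ be a finite-index subgroup of $\Mod_g$ containing $\I_g$.
\begin{enumerate}
\item (Mennicke) The group $\Gamma$ contains a level subgroup.
\item (Hain) We have $H^1(\Gamma,\R)=0$. The same holds for the level subgroups of a surface of genus at least 3 with one boundary component.
\item (Putman) The space $H^2(\Gamma,\R)$ has dimension 1.
\item (Johnson) The group $\I_g$ is generated by the $\Mod_g$-conjugates of a bounding pair map of genus 1. For every prime $p$, the action of $\Mod_g$ on $H_1(\I_g,\Z/p)$ factors through $\Sp_{2g}(\Z/p)$.
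\end{enumerate}
\end{theorem*}

We refer to \cite{ACG} for the following facts on moduli spaces. Let $g\ge6$, $\ell\ge3$ and $\Gamma=\Mod_g[\ell]$. The moduli space $X=\M_g[\ell]$ is a smooth aspherical quasi-projective variety of dimension $n=3g-3$, with fundamental group $\Gamma$. The normalization in $X$ of the Deligne--Mumford compactification $\overline\M_g$ is projective. At the curves having a single node, which is separating, it is smooth and its boundary is smooth. Let $\Xb$ be a projective resolution which changes neither $X$ nor this locus, and such that $D=\Xb\setminus X$ has simple normal crossings.

A positive multiple of the Hodge class $\lambda\in H^2(\Xb,\R)$ is the pull-back of the hyperplane class under the map to a projective embedding of the Satake compactification. So $\lambda$ has a smooth semipositive representative $\omega_\lambda$, which is positive on a dense open set. In genus at least 3, the Satake boundary has codimension at least 2. Hence
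\begin{equation}\label{eq-satake}
\lambda^{n-1}\cdot D_j=0\qquad\text{for every component }D_j\text{ of }D.
\end{equation}
For the same reason, $\M_h[\ell]$ contains smooth compact curves for all $h\ge3$, and $\lambda$ is positive on them. By Putman's theorem, $\lambda$ spans $H^2(X,\R)$. It follows that $H^2(\Xb,\R)$ is spanned by $\lambda$ and the classes of the $D_j$.

Let $\Sigma_1\subset\Sigma$ be a subsurface of genus 3 with one boundary component, and let $A_1:=\Gamma\cap\Mod(\Sigma_1)$, which is its level $\ell$ subgroup. Pinching $\partial\Sigma_1$ gives a stratum $\M_{3,1}[\ell]\times\M_{g-3,1}[\ell]$ in the smooth locus of $D$. Choose a smooth compact curve in $\M_3[\ell]$, and let $Y\subset\M_{3,1}[\ell]$ be the universal family over it. We embed the projective surface $Y$ in the stratum by fixing a point of the second factor.

The normal bundle of $D$ along $Y$ is the vertical tangent bundle of $Y$, and $\lambda|_Y$ is the pull-back of the Hodge class of $\M_3[\ell]$. If $U$ is a tubular neighborhood of $Y$ in $\Xb$, then $U\setminus D$ retracts onto the circle bundle of this normal bundle. Its monodromy is contained in $A_1$, since the component of genus $g-3$ does not vary.

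\begin{lemma}\label{lem-curves}
There are irreducible curves $Z_1,Z_2\subset Y$ such that
\[
D\cdot Z_1\ne0,\qquad D\cdot Z_2\ne0,\qquad\lambda\cdot Z_1=0,\qquad\lambda\cdot Z_2>0.
\]
Moreover, the restriction of $\lambda$ to $H^2(A_1,\R)$ is non-zero.
\end{lemma}

\begin{proof}
Let $Z_1$ be a fiber of $Y$, so that $D\cdot Z_1=-4$ and $\lambda\cdot Z_1=0$. As $Z_1$ is a difference of very ample divisors, there is a smooth very ample curve $Z_2$ with $D\cdot Z_2\ne0$. It dominates the base, so $\lambda\cdot Z_2>0$. These numbers show that $\lambda|_Y$ is not a multiple of $D|_Y$. By the Gysin sequence, $\lambda$ is non-zero on $U\setminus D$, and hence on $A_1$.
\end{proof}

\subsection{Fixed points of Dehn twists}

\begin{lemma}\label{lem-twists}
Let $g\ge5$ and let $\Gamma'$ be any finite-index subgroup of $\Mod_g$, acting on $\R$. Let $P<\Gamma'$ be a subgroup having a finite-index subgroup which consists of multitwists about a fixed multicurve. Then $P$ has a fixed point.
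\end{lemma}

\begin{proof}
We first show that a power $\tau_c^N\in\Gamma'$ of a Dehn twist has a fixed point. We choose two subsurfaces $\Sigma_1,\Sigma_2$ with disjoint interiors, both having $c$ as a boundary component. If $c$ is separating, they are its two sides. If not, we cut $\Sigma$ along $c$ and split the result into two pieces of genus at least 2, each containing one copy of $c$.

Let $H_i<\Mod(\Sigma_i)$ be the preimage of $\Gamma'$. The two groups act on $\R$ and their actions commute. Let $h:H_i\to\R$ be given by Lemma \ref{lem-commuting}, and let $V:\Mod(\Sigma_i)\to\R$ be its transfer. As $\tau_c$ is central in $\Mod(\Sigma_i)$, we have
\[
V(\tau_c^N)=[\Mod(\Sigma_i):H_i]\,h(\tau_c^N).
\]
It is therefore enough to show that $V=0$.

If $c$ is non-separating, this holds because $\Sigma_i$ has genus at least 2. If $c$ is separating, consider a non-separating twist of $\Sigma_i$. Its image under $V$ is a sum of values of $h$ on powers of non-separating twists. These powers have fixed points by the first case, so the sum is zero. Since such twists generate $\Mod(\Sigma_i)$, we get $V=0$ again.

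Next, finitely many commuting homeomorphisms, each with a fixed point, have a common one. Indeed, if $\tau$ has a fixed point and preserves a non-empty closed set, then the forward or backward orbit of a point of this set converges to a fixed point of $\tau$ in it. One concludes by induction. Thus a finite-index subgroup of $P$ has a fixed point. So does $P$, because a finite orbit in $\R$ is a single point.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-line} and \ref{thm-circle}}

\begin{proposition}\label{prop-main}
Let $g\ge6$, $\ell\ge3$ and $\Gamma=\Mod_g[\ell]$. Let $\Sigma_1,\Sigma_2\subset\Sigma$ be disjoint subsurfaces of genus 3 with one boundary component, and let $f\in\Gamma$ be supported outside them. Let $\Gamma'$ be a normal subgroup of finite index of $\Gamma$ such that $f$ generates $\Gamma/\Gamma'$. Then every action of $\Gamma'$ on $\R$ is trivial.
\end{proposition}

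\begin{proof}
Suppose that $\Gamma'$ has a non-trivial action.

\underline{Step 1.} We apply Theorem \ref{thm-kahler}.

Let $X'\to X$ be the finite cover with group $\Gamma'$. Above the smooth locus of $D$, the normalization of $\Xb$ in $X'$ is smooth and has smooth reduced boundary. Resolving it elsewhere, we obtain a projective compactification $\pi:\Xb'\to\Xb$ whose boundary $D'$ has simple normal crossings.

Up to finite index, the local monodromy at a point of $\overline\M_g$ is generated by the twists about the vanishing cycles. So the local groups of $X'$ satisfy the assumption of Lemma \ref{lem-twists}. Let $\rho$, $\Omega$ and $T_0$ be given by Theorem \ref{thm-kahler} for $X'$.

\underline{Step 2.} Set $A_i:=\Gamma\cap\Mod(\Sigma_i)$ and $A_i':=A_i\cap\Gamma'$. We show that $\rho(A_1')$ or $\rho(A_2')$ has a fixed point.

Let $N:=[\Gamma:\Gamma']$ and $H_i:=\{(a,j)\in A_i\times\Z\mid af^j\in\Gamma'\}$. These two groups are finitely generated, and their actions by $\rho(af^j)$ commute. Let $h:H_i\to\R$ be given by Lemma \ref{lem-commuting}. Since $f$ generates $\Gamma/\Gamma'$, the projection $H_i\to A_i$ is onto, and its kernel is generated by $(1,N)$. So the morphism
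\[
(a,j)\longmapsto h(a,j)-\tfrac jN\,h(1,N)
\]
descends to $A_i$, and it vanishes by Hain's theorem. In particular $A_i'\times\{0\}\subset\ker h$, and $\rho(A_i')$ has a fixed point. We can assume that $i=1$.

Every $\Gamma$-conjugate of $A_1'$ is also a $\Gamma'$-conjugate, because $\Gamma=\Gamma'\langle f\rangle$ and $f$ centralizes $A_1$. So all these conjugates have fixed points.

\underline{Step 3.} We show that $T_0=0$.

Let $Y,U,Z_1,Z_2$ be associated with $\Sigma_1$ as in Subsection \ref{ss-moduli}. Let $Z'$ be an irreducible component of $\pi^{-1}(Z_1)$ or of $\pi^{-1}(Z_2)$. It is a curve in the smooth locus of $D'$. Near $Z'$, the divisor $\pi^*D$ is a positive multiple of $D'$, so $D'\cdot Z'\ne0$.

The monodromy of the corresponding component of $\pi^{-1}(U\setminus D)$ lies in a $\Gamma$-conjugate of $A_1'$. By Step 2 and Theorem \ref{thm-kahler}-(b), we have $\Omega\cdot Z'=0$. The projection formula then gives
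\[
\pi_*\Omega\cdot Z_1=\pi_*\Omega\cdot Z_2=0.
\]
Write $\pi_*\Omega=a\lambda+\sum_jb_jD_j$, where $D_0$ is the component containing $Y$. It is the only component that meets $Y$. By Lemma \ref{lem-curves}, intersecting with $Z_1$ gives $b_0=0$, and intersecting with $Z_2$ then gives $a=0$. From \eqref{eq-satake} and Theorem \ref{thm-kahler}-(a), we obtain
\[
\int_{X'}T_0\wedge\pi^*\omega_\lambda^{n-1}=\pi_*\Omega\cdot\lambda^{n-1}=0.
\]
Both $T_0$ and $\pi^*\omega_\lambda$ are continuous and semipositive, and the latter is positive on a dense open set. Hence $T_0=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-line}]
By Mennicke's theorem, $\Gamma$ contains some $\Mod_g[\ell]$ with $\ell\ge3$. This subgroup acts trivially, by Proposition \ref{prop-main} with $f=1$. So $\Gamma$ acts through a finite group, and a finite group acts trivially on $\R$.
\end{proof}

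\begin{proof}[Proof of Theorem \ref{thm-circle}]
Let $e\in H^2(\Gamma,\Z)$ be the Euler class of the action. By Putman's theorem, its image in $H^2(\Gamma,\R)$ is $c\lambda$ for some $c\in\R$. Take a level subgroup contained in $\Gamma$, and its subgroups $A_1,A_2$ supported on two disjoint subsurfaces of genus 3 with one boundary component. By Lemma \ref{lem-commuting}, $c\lambda$ vanishes on $A_1$ or on $A_2$. So $c=0$ by Lemma \ref{lem-curves}.

It follows that $e$ is the image under the Bockstein map of a morphism $\chi:\Gamma\to\R/\Z$. The image of $\chi$ is finite by Hain's theorem. The class $e$ vanishes on $\ker\chi$, so the action of $\ker\chi$ lifts to an action on $\R$.

We claim that the cyclic group $Q:=\chi(\I_g)$ is generated by the image of a single bounding pair map of genus 1. Let $f_0$ be such a map. By Johnson's theorem, for each prime $p$ dividing $|Q|$ there is $\gamma_p\in\Mod_g$ such that $\chi(\gamma_pf_0\gamma_p^{-1})\notin pQ$. Moreover, this condition depends only on the image of $\gamma_p$ in $\Sp_{2g}(\Z/p)$. As $\Mod_g$ surjects onto $\prod_p\Sp_{2g}(\Z/p)$, one element $\gamma$ works for all these primes. The map $f:=\gamma f_0\gamma^{-1}$ proves the claim.

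This map is supported in a subsurface of genus 2 with one boundary component. Since $g\ge8$, the complement contains two disjoint subsurfaces of genus 3 with one boundary component. Choose $\ell\ge3$ such that $\Mod_g[\ell]\subset\I_g\cdot\ker\chi$, and set $\Gamma':=\Mod_g[\ell]\cap\ker\chi$. Then $\Mod_g[\ell]/\Gamma'\simeq Q$ is generated by $f$. By Proposition \ref{prop-main}, the lifted action of $\Gamma'$ on $\R$ is trivial. So the finite-index subgroup $\Gamma'$ of $\Gamma$ acts trivially on the circle.
\end{proof}

\begin{remark}
By Lemma \ref{lem-twists}, Theorem \ref{thm-kahler} applies to every torsion-free finite-index subgroup of $\Mod_g$, $g\ge5$, which acts non-trivially on $\R$. What we lack in order to answer Farb's question for all of them is a substitute for the theorems of Hain and Putman.
\end{remark}

\end{document}
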